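\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\let\pa=\partial
\let\om=\omega
\let\ve=\varepsilon
\def\R{\mathbf R}

\begin{document}

\title[Classification of blow-off singularities]{Classification of blow-off singularities for the steady Prandtl equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniform injection through a flat plate drives the wall shear of a steady Prandtl layer to zero at a finite station $x^*$. We find all the rates at which this happens for increasing data. Every solution has a finite order $k\ge1$, which determines its rate. For $k\ge2$ the shear behaves like $(x^*-x)^k|\log(x^*-x)|^{-k/(k-1)}$, and each such order is attained by smooth data. The case $k=2$ is the law proposed by Catherall, Stewartson and Williams in 1965. For fixed data, the injection speeds giving order at least $m$ form a set of Hausdorff dimension at most $1/m$. The proof combines barrier functions with a count of sign changes and an exact transport identity.
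\end{abstract}
\maketitle

\section{Introduction}

The boundary layer on a porous flat plate is governed by
\begin{equation}\label{P}
\left\{\begin{aligned}
&u\pa_xu+v\pa_yu-\pa_y^2u=0,\quad \pa_xu+\pa_yv=0,\quad x>0,\ y>0,\\
&u|_{x=0}=u_0,\quad u|_{y=0}=0,\quad v|_{y=0}=V,\quad \lim_{y\to+\infty}u=1,
\end{aligned}\right.
\end{equation}
where the constant $V>0$ is the injection speed. Throughout the paper we assume that
\begin{equation}\label{data}
u_0\in C^1([0,+\infty)),\quad u_0(0)=0,\quad 0<u_0'\le C,\quad u_0(+\infty)=1,
\end{equation}
or that $u_0\equiv1$, which describes a uniform stream meeting the leading edge.

In the Crocco variables $\eta=u$, $\om(x,\eta)=\pa_yu$, the system becomes
\begin{equation}\label{C}
\eta\om_x=\om^2\om_{\eta\eta}\quad(0<\eta<1),\qquad \om_\eta(x,0)=V,\quad \om(x,1)=0,\quad \om|_{x=0}=\om_0,
\end{equation}
with $\om_0\equiv+\infty$ when $u_0\equiv1$. By a solution we mean a function that is positive for $0\le\eta<1$, is smooth in the interior, and has $\om,\om_\eta$ continuous up to $\eta=0$ for $x>0$. We require $\om\to0$ as $\eta\to1$ locally uniformly in $x>0$, and $1/\om\to1/\om_0$ as $x\to0$ locally uniformly on $[0,1)$. There is a unique maximal solution. It lives on a bounded interval $(0,x^*)$, and the wall shear
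$$\tau=\pa_yu(x,0)=\om(x,0)$$
tends to zero as $x\to x^*$ (Proposition \ref{exist}). This kind of separation is called blow-off.

When $V=0$, Oleinik's solutions \cite{OS} are global and converge to the Blasius profile, as shown by Serrin \cite{Se}. Rates were obtained by Iyer \cite{I} for small perturbations and by Wang and Zhang \cite{WZ} for large data. Sharp rates are in \cite{JLY,GZ}. Under an adverse pressure gradient, Dalibard and Masmoudi \cite{DM} constructed solutions with Goldstein's square root singularity, and Shen, Wang and Zhang \cite{SWZ} proved an upper bound for general data. Recently Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed solutions with the rates $(x^*-x)^{n/2}$, $n\in\mathbf N$. These works do not show that a list of rates is complete.

Blow-off involves no pressure gradient, and its singularity is different. Catherall, Stewartson and Williams \cite{CSW} studied $u_0\equiv1$ numerically and by formal matching, and proposed that $\tau$ is proportional to $(x^*-x)^2/\log^2(x^*-x)$. See also \cite{Ka}. We know of no published proof that this law occurs, or of any published classification. The local structure at separation is among the open problems in \cite[p.~501]{OS}.

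We determine the complete list of blow-off rates. Let $\gamma$ be Euler's constant, and write $A\sim B$ if $A/B\to1$.

\begin{theorem}\label{T1}
For every $V>0$ and every $u_0$ as above there is an integer $k\ge1$, called the order, such that as $\theta=x^*-x\to0$,
\begin{equation}\label{laws}
\tau\sim\begin{cases}
e^{-2-\gamma}V^3\,\theta\,e^{-\sqrt{2|\log\theta|}},&k=1,\\[2pt]
C\,\theta^k\,|\log\theta|^{-\frac k{k-1}},&k\ge2,
\end{cases}
\end{equation}
where $C>0$ depends on the solution. For each $x\in(0,x^*)$, the function $y\mapsto u(x,y)-V\int_0^yu(x,y')dy'$ changes sign finitely many times, and at least $k$ times.
\end{theorem}

In particular the shear never vanishes to infinite order. The second result shows that none of the higher laws can be removed.

\begin{theorem}\label{T2}
For every $V>0$ and every integer $k\ge2$ there is a smooth $u_0$ satisfying \eqref{data} whose solution has order $k$.
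\end{theorem}

The third result measures how rare they are.

\begin{theorem}\label{T3}
Fix $u_0$ and an integer $m\ge2$. The set of $V>0$ for which the order is at least $m$ has Hausdorff dimension at most $1/m$.
\end{theorem}

\begin{remark}
The scaling $(x,\om)\mapsto(V^2x,\om/V)$ reduces \eqref{C} to $V=1$ and preserves $\om_0\equiv+\infty$. So for $u_0\equiv1$ the order does not depend on $V$, and it equals $1$ by Theorem \ref{T3}. Thus the law of \cite{CSW} is a true singularity of \eqref{P}, but not for the data for which it was proposed. We do not treat non-monotone data or non-uniform injection, and we do not know whether the bound $1/m$ is attained.
\end{remark}

\begin{remark}
The squares of the melting radii constructed by Had\v zi\'c and Rapha\"el \cite{HR} for the planar Stefan problem have the same form as \eqref{laws}. Radial Stefan singularities are classified in \cite{KW}, and the factor $e^{-2-\gamma}$ also occurs in Keller--Segel collapse \cite{CGMN}. These results are not used below.
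\end{remark}

Our barrier arguments are in the spirit of the method of \cite{WZ}, which develops that of \cite{Se}. There one regards the perturbation as a solution of a linear equation whose coefficient is the unknown flow, and compares it with explicit barrier functions, glued along ridges where necessary. We work at the blow-off point, around the profile $\om=V\eta$. Barriers control the thin wall layer (Lemmas \ref{wall} and \ref{limit}) and yield Theorem \ref{T3}. Outside that layer the flow obeys the planar heat equation to leading order.

Several other ideas are borrowed. The competition between modes is in the spirit of \cite{FK}, the choice of scales in Section 4 follows \cite{Si}, and topological shooting is used as in \cite{HV}. Rates were related to zero numbers for another equation in \cite{MS}, and the counting along a monotone family in Section 6 resembles \cite{FRS}.

\section{Blasius profile and Crocco coordinates}

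Set
$$\phi=V-\om_\eta,\qquad X=\int_0^\eta\frac{\eta'}{\om}\,d\eta'=\int_0^yu\,dy',\qquad \mathcal L=\pa_x-\pa_\eta\Big(\frac{\om^2}\eta\pa_\eta\Big).$$
Thus $X$ is the Von Mises variable. From \eqref{C} we get
\begin{equation}\label{eqs}
\mathcal L\phi=0,\quad \phi|_{\eta=0}=0,\qquad X_x=\phi=V-\frac1{X_\eta}+\frac{\eta X_{\eta\eta}}{X_\eta^2}.
\end{equation}
The classical theory of uniformly parabolic equations in one space variable \cite{LSU} is used without further comment.

\subsection{Comparison lemmas}
Let $f$ be the Blasius profile, $f'''+\frac12ff''=0$, and define $\om_B$ by $\om_B\circ f'=f''$. Then $x^{-1/2}\om_B$ solves \eqref{C} with $V=0$, and
$$\om_B'\le0,\qquad\om_B(1)=0,\qquad\int_0^1\frac{d\eta}{\om_B}=+\infty.$$

\begin{lemma}\label{comp}
Every solution satisfies $\om\le x^{-1/2}\om_B$. If $\bar\om$ solves \eqref{C} with a real number $\bar V\le V$ and data $\bar\om_0\ge\om_0$, then $\om\le\bar\om$ as long as both exist.
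\end{lemma}

\begin{proof}
We have $\pa_x(\eta/\bar\om-\eta/\om)=(\om-\bar\om)_{\eta\eta}$ and $(\om-\bar\om)_\eta\ge0$ at $\eta=0$. Kato's inequality gives, for $b<1$,
$$\frac d{dx}\int_0^b(b-\eta)\Big(\frac\eta{\bar\om}-\frac\eta\om\Big)_+d\eta\le\om(x,b).$$
Take first $\bar\om=(x-x_1)^{-1/2}\om_B$, integrate from $x_1>0$, and let $b\to1$ and then $x_1\to0$. This proves the first claim. Hence $\int_0^x\om(x',b)dx'\to0$ as $b\to1$, and the second claim follows by integrating from $0$.
\end{proof}

For $b<1$, the function
\begin{equation}\label{low}
(K+4x)^{-1/2}\,\eta(b-\eta)
\end{equation}
is a strict subsolution on $(0,b)$ that vanishes at both ends. If it lies below $\om$ at some station, it does so as long as $\om$ exists.

\begin{lemma}\label{wall}
If $|\om_\eta|\le K$ and $\om\ge(8K+2)d$ on $[x_1-d,x_1]\times[0,d]$, then $|\phi(x_1,\eta)|\le(K+V)(\eta/d)^{3/2}$ for $\eta\le d$.
\end{lemma}

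\begin{proof}
Let $B=(\eta/d)^{3/2}+(x_1-x)/d$. Since $(\om^2\eta^{-1/2})_\eta\le-\frac14\om^2\eta^{-3/2}$, we have $\mathcal LB\ge-d^{-1}+\frac38\om^2d^{-3}>0$. On the parabolic boundary $(K+V)B\pm\phi\ge0$, so the same holds inside.
\end{proof}

\subsection{The maximal solution}

\begin{proposition}\label{exist}
Problem \eqref{C} has a unique maximal solution, and it gives a classical solution of \eqref{P}. Moreover:

{\rm1.} $x^*<+\infty$ and $\tau\to0$ as $x\to x^*$. The function $\om$ extends continuously to $x=x^*$, and $\om(x,\cdot)$ is positive and real analytic on $(0,1)$ for $0<x\le x^*$.

{\rm2.} If uniformly bounded data converge to $\om_0$ locally uniformly on $[0,1)$, the solutions converge locally uniformly on $[0,x^*)\times[0,1)$.

{\rm3.} If $\om_0$ is smooth on $[0,1)$, then $|\phi|$ on $(0,x]\times[0,\frac14]$ is bounded by its supremum on $\{x=0\}$ and $\{\eta=\frac14\}$ in that rectangle.
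\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{comp}.

\emph{Local existence.} Let $b\in[\frac12,1)$. Let $\beta$ be smooth with $0<\beta<\om_0$ on $[0,b)$, $\beta(b)=0$, and $\beta'=2V$ near $0$. For large $K$ and $Kx<\log2$, the function $e^{-Kx}\beta$ is a strict subsolution with slope larger than $V$ near the wall. Likewise, if $\bar\beta>\om_0$ is smooth on $[0,1]$ and constant near $0$, then $e^{Kx}\bar\beta$ is a supersolution for a short time.

Solve the equation on $[\ve,1-\ve]$, with $\om_\eta=V$ at $\eta=\ve$ and a constant value in $(0,\om_B(1-\ve))$ at $\eta=1-\ve$. Use smooth positive compatible data that approximate $\om_0$. The barriers above, together with \eqref{low} and $x^{-1/2}\om_B$, give solutions on an interval $(0,x_0)$, where $x_0\le1$ depends only on $V$ and $\inf_{[0,1/2]}\om_0$. They also give upper and positive lower bounds on compact subsets of $(0,x_0)\times[0,1)$, uniformly in $\ve$. By varying $\beta$ and $\bar\beta$, they show that any limit takes the data.

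To bound the gradient near the wall we use Kruzhkov's doubling \cite{Kr}. Reflect $q=\om-V\eta$ evenly about $\eta=\ve$, so that $q_x=Dq_{\eta\eta}$ with $D\ge c>0$. For $\ve\le\eta_1\le\frac18$ and $d=\eta'-\eta$, consider
$$\pm\big(q(x,\eta')-q(x,\eta)\big)-K_2(d-d^2)-K_1\big((\eta-\eta_1)^2+x_1-x\big)$$
on $x_1/2\le x\le x_1$, $|\eta-\eta_1|\le\frac1{16}$, $0\le d\le\frac1{16}$. For $1\ll K_1\ll K_2$ it is nonpositive on the parabolic boundary. At a positive maximum the equation would give $0\le K_1-2cK_2$, which is false. So $|q_\eta(x_1,\eta_1)|\le K_2$.

The proof of Lemma \ref{wall} now gives $|\phi|\le C\eta^{3/2}$, uniformly in $\ve$. Hence a subsequence converges to a solution. The same compactness, with uniqueness and iteration in $x$, proves item 2. Item 3 follows from the maximum principle for the approximations, whose data can be chosen without increasing $\sup_{\eta\le1/4}|\phi|$.

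Define $u$ by $y=\int_0^ud\eta/\om$, and set $v=(u_{yy}-uu_x)/u_y$. By Lemma \ref{comp}, $u$ is defined for all $y\ge0$. At fixed $u$ we have $y_x=\int_0^u\phi_\eta\eta^{-1}d\eta=O(\sqrt u)$, so $v\to V$ at the wall. Then \eqref{C} gives \eqref{P}.

\emph{Blow-off.} We have
$$\frac d{dx}\int_0^b\frac{\eta(b-\eta)}\om\,d\eta=Vb+\tau-\om(x,b).$$
For large $x$ the integral is $O(\sqrt x)$ by \eqref{low}, while $\om(x,b)=O(x^{-1/2})$. Hence $x^*<+\infty$.

By \eqref{low}, $\om$ is smooth up to $x=x^*$ for $0<\eta<1$. The maximum principle then bounds $\phi$ on $[x^*/2,x^*)\times[0,\frac12]$, so $\om$ is continuous up to $(x^*,0)$. If $\om(x^*,0)>0$, local existence would extend the solution. Finally, smooth solutions of an analytic parabolic equation are analytic in the space variable \cite{F}. This also applies at $x^*$, because on a compact subinterval of $(0,1)$ we can continue $\om$ by solving a Dirichlet problem.
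\end{proof}

\subsection{Some properties near the blow-off point}
From now on $V=1$ unless stated otherwise. Put
$$t=x-x^*=-\theta,\quad s=-\log\theta,\quad z=\frac\eta\theta,\quad g=\frac\tau\theta,\quad\ell=-\log g,$$
and regard $\tau,g,\ell$ as functions of $\theta$. Let
$$Q_r=[-r,0)\times[0,r],\qquad a(r)=\sup_{Q_r}|\phi|.$$

\begin{lemma}\label{small}
$a(r)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Since $\phi$ is bounded and $\om\ge c\eta$, near $(0,0)$ the function $\om$ is comparable to $\tau+\eta$. So $X$ is comparable to $\eta^2/(\tau+\eta)$. Take $\eta=K(\tau(\theta)+|\theta-\theta'|)$ with $K$ large. Then $X(-\theta,\eta)\ge c\eta$, and $|X_t|\le C$ gives $X(-\theta',\eta)\ge c\eta/2$. Therefore
\begin{equation}\label{tlip}
\tau(\theta')\le C\big(\tau(\theta)+|\theta-\theta'|\big)
\end{equation}
for small $\theta,\theta'$. Lemma \ref{wall} with $d$ a small multiple of $\tau$ now gives $|\phi|\le C(\eta/\tau)^{3/2}$.

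Suppose $a(0+)=M>0$, and take $(t_n,\eta_n)\to(0,0)$ with $|\phi(t_n,\eta_n)|\to M$. Then $\tau(-t_n)\le C\eta_n$. By \eqref{tlip}, the solutions $\om(t_n+\eta_nt,\eta_n\eta)/\eta_n$ lie between $c\eta$ and $C(1+|t|+\eta)$ for $t\le0$. A subsequence converges smoothly on compact subsets of $\{t\le0,\eta>0\}$ to some $\bar\om$. By dominated convergence, the corresponding $\bar X$ and $\bar\phi$ satisfy $\bar X_t=\bar\phi$.

Since $|\bar\phi|$ attains its maximum $M$ at $(0,1)$, the strong maximum principle gives $\bar\phi\equiv\pm M$. Then $\bar\om_{\eta\eta}=0$, so $\bar\om_t=0$ and $\bar\phi=\bar X_t=0$. This is a contradiction.
\end{proof}

Fix $r_0$ small, with $a(r_0)\le\frac14$. The perturbation $Z=\eta-X$ satisfies
\begin{equation}\label{Z}
Z_t=-\phi=(\om Z_\eta)_\eta,\qquad Z|_{\eta=0}=0,\qquad Z_\eta=1-\eta/\om.
\end{equation}
Let $H(\tau,\eta)=\tau\log(1+\eta/\tau)$. If $|\phi|\le a\le\frac12$ on $\{t\}\times[0,\eta]$, then integration in $\eta$ gives
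\begin{equation}\label{inner}
|\om-\tau-\eta|\le a\eta,\qquad\Big|Z_\eta-\frac\tau{\tau+\eta}\Big|\le2a,\qquad|Z-H(\tau,\eta)|\le2a\eta.
\end{equation}
Using this at $t=0$ and $Z_t=-\phi$, we find
\begin{equation}\label{Zb}
|Z|\le3ra(r)\ \text{ in }Q_r,\qquad g\log(1+1/g)\le5a(\theta).
\end{equation}
In particular $g\to0$.

We use Sturm's theorem in the following form \cite{A,Ma}. If a solution of the linear equation $Y_t=(\om Y_\eta)_\eta$ is continuous on $[t_0,t_1]\times[0,b]$, vanishes at $\eta=0$ and does not vanish at $\eta=b$, then its number of sign changes in $(0,b)$ is nonincreasing in $t$.

Let $N(t)$ be the number of sign changes of $Z(t,\cdot)$ in $(0,1)$. This function is analytic, is positive near $\eta=0$ when $t<0$, and tends to $-\infty$ as $\eta\to1$ by Lemma \ref{comp}. Hence $N(t)$ is finite and nonincreasing. Also, the zeros of $Z(0,\cdot)$ in $(0,1)$ are isolated.

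\section{Finite order of vanishing}

The purpose of this section is to bound the order of vanishing of $Z$ by $N(t)$.

\subsection{The perturbation equation}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\R_+,e^{-z}dz)$. The Laguerre polynomials $L_j$ form an orthonormal basis, with $L_j(0)=1$ and $\int zL_j'\varphi'e^{-z}dz=j\langle L_j,\varphi\rangle$. Fix $b<1$ and a smooth cutoff $\chi(\eta)$ that equals $1$ on $[0,b/2]$, is positive on $[0,b)$ and vanishes for $\eta\ge b$.

In this subsection $t=0$ need not be the blow-off time. We assume only that, on an interval of times with $0<\theta\le b/2$,
\begin{equation}\label{hyp}
|\phi|\le\ve\ \text{ for }\eta\le b,\qquad0<\tau\le\ve\theta.
\end{equation}
Let $\zeta(z)$ be $0$ for $z\le\ve$, be $1$ for $z\ge\sqrt\ve$, and be linear in $\log z$ in between. For a bounded solution of $Y_t=(\om Y_\eta)_\eta$ on $(0,b)$ with $Y|_{\eta=0}=0$, define
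$$w(s,z)=(\chi Y)(t,\theta z),\qquad m_j=\langle w,\zeta L_j\rangle,\qquad F_{n,\kappa}=(1+\kappa)\sum_{j\le n}m_j^2-\|w\|^2.$$

\begin{lemma}\label{cone}
Let $n\ge0$, $\kappa>0$, and let $\ve$ be small in terms of $n,\kappa$. Then
\begin{align}
\frac d{ds}F_{n,\kappa}&\ge-(2n+1)F_{n,\kappa}+\tfrac12\min(\kappa,1)\|w\|^2-\mathcal R,\label{F}\\
\frac d{ds}\|w\|^2&\le-\big(2n+\tfrac32\big)\|w\|^2+(2n+2)\sum_{j\le n}m_j^2+\mathcal R,\label{E}
\end{align}
where $\mathcal R=Ce^{-c/\theta}\sup|Y|^2$, and $C,c>0$ depend only on $n,\kappa,\ve,\chi$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $\ve\to0$. With $\Omega=\om/\theta$,
$$w_s=(\Omega w_z)_z-zw_z+f_0+\pa_zf_1,$$
where $f_0,f_1=O(\sup|Y|)$ are supported in $z\ge b/(2\theta)$. By Young's inequality these two terms produce only $\mathcal R$ and errors of the type kept below, so we omit them.

By \eqref{hyp}, $\Omega\ge(1-\ve)z$ and $|\Omega-z|^2\le\ve(1+z)\Omega$. Write $w_j=\langle w,L_j\rangle$ and $\mathcal D=\int\Omega w_z^2e^{-z}dz$. Then $m_j=w_j+o(1)\|w\|$ and $\mathcal D\ge(1-\ve)\sum jw_j^2$. Integration by parts gives
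$$\int zw^2e^{-z}\le2\|w\|^2+4\int zw_z^2e^{-z}.$$
Consequently
$$\frac d{ds}\|w\|^2=-2\mathcal D+2\int(\Omega-z)w_zwe^{-z}=-2\mathcal D+o(1)(\mathcal D+\|w\|^2).$$
Since $\zeta(0)=0$ and $\int\Omega\zeta_z^2\,dz\le C/|\log\ve|$,
$$\frac{dm_j}{ds}=-\int\Omega w_z(\zeta L_j)_ze^{-z}+\int(\Omega-z)w_z\zeta L_je^{-z}=-jw_j+o(1)\mathcal D^{1/2}.$$
The first identity gives \eqref{E}. Together they bound $\frac d{ds}F_{n,\kappa}+(2n+1)F_{n,\kappa}$ from below by
$$\kappa\sum_{j\le n}(2n+1-2j)w_j^2+\sum_{j>n}(2j-2n-1)w_j^2-o(1)\sum_j(1+j)w_j^2,$$
and \eqref{F} follows.
\end{proof}

\subsection{Sign changes near the blow-off point}
Now $t=0$ is again the blow-off time.

\begin{proposition}\label{finite}
Let $n\ge0$ and suppose that $|Z|\le C(\theta+\eta)^{n+3/4}$ near $(0,0)$. Then for every $b>0$, the function $Z(t,\cdot)$ changes sign at least $n+1$ times in $(0,b)$ for all $t$ close to $0$. In particular $N(t)\ge n+1$ for all $t$.
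\end{proposition}

\begin{proof}
Fix $\ve$ as in Lemma \ref{cone} with $\kappa=1$. Decrease $b$ so that $a(b)\le\ve$ and $Z(0,b)\ne0$. Let $t_0=-\theta_0=-e^{-s_0}$ be any time close enough to $0$. Then \eqref{hyp} holds and $Z(t,b)\ne0$ for $t\ge t_0$.

Choose a smooth $\chi_1(z)$ with values in $[0,1]$ that vanishes near $z=0$ and near the finitely many zeros of $Z(t_0,\theta_0z)$. We can make $\|(1-\chi_1)L_j\|$ small for $j\le n$ while keeping the support of $\chi_1$ in an interval that depends only on $n$. For $\mathbf c\in\R^{n+1}$, let $Y^{\mathbf c}$ solve the linear equation on $(0,b)$ with zero boundary values and data $\chi_1\sum c_jL_j$ at $t_0$.

Then $|Y^{\mathbf c}|\le C_n|\mathbf c|$ and $F_{n,1}(s_0)\ge|\mathbf c|^2/2$. Since $\theta_0$ is small, \eqref{F} gives
$$2\sum_{j\le n}m_j^2\ge F_{n,1}\ge\tfrac14|\mathbf c|^2(\theta/\theta_0)^{2n+1}.$$
So the linear map $\mathbf c\mapsto(m_0,\dots,m_n)(s)$ is invertible, and its inverse has norm $O(\theta^{-n-1/2})$. The moments of $Z$ are $O(\theta^{n+3/4})$. Hence for each large $s$ there is $\mathbf c=O(\theta^{1/4})$ such that the moments $m_0,\dots,m_n$ of $Z+Y^{\mathbf c}$ vanish at time $s$.

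At that time $Z+Y^{\mathbf c}$ is orthogonal to all polynomials of degree at most $n$ for a weight that is positive on $\ve\theta<\eta<b$. It is also nonzero at $\eta=b$. So it changes sign at least $n+1$ times in $(0,b)$. By Sturm's theorem the same is true at $t_0$. But when $\mathbf c$ is small, $Z+Y^{\mathbf c}$ and $Z$ have the same sign at $t_0$.
\end{proof}

By \eqref{Zb}, the hypothesis always holds with $n=0$.

\section{Blow-off rates}

This section contains the proof of Theorem \ref{T1}. A positive function $h$ is slowly varying if $h(R\theta)/h(\theta)\to1$ as $\theta\to0$ for each $R>0$, and then $\theta^\nu h$ is regularly varying of index $\nu$. We use two facts from \cite[Chapter 1]{BGT}, valid for $\beta>0$:
\begin{equation}\label{RV}
\frac{h(\sigma)}{h(\theta)}\le C_\beta\max\Big(\frac\sigma\theta,\frac\theta\sigma\Big)^\beta,\qquad\int_0^\theta\sigma^{\beta-1}h(\sigma)d\sigma\sim\frac{\theta^\beta h(\theta)}\beta.
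\end{equation}

\subsection{The leading profile}
The polynomials $P_n(t,\eta)=\theta^nL_n(\eta/\theta)$ span the polynomial solutions of $P_t=(\eta P_\eta)_\eta$.

\begin{lemma}\label{limit}
Let $r_j\to0$ and $\phi_j(t,\eta)=\phi(r_jt,r_j\eta)/a(r_j)$. Suppose $\sup_{Q_R}|\phi_j|\le CR^\beta$ for $1\le R\le r_0/r_j$. Then a subsequence converges, locally uniformly in $\{t\le0,\eta>0\}$, to a finite combination $P$ of the $P_n$. Moreover $\sup_{Q_R}|\phi_j|\to\sup_{Q_R}|P|$ for every $R>0$.
\end{lemma}

\begin{proof}
By \eqref{inner} and \eqref{Zb}, $\om(r_jt,r_j\eta)/r_j\to\eta$, smoothly where $\eta>0$. So a subsequence of $\phi_j$ converges to a solution of $P_t=(\eta P_\eta)_\eta$. The function $P(t,|\xi|^2/4)$ solves the heat equation for $\xi\in\R^2\setminus\{0\}$ and is bounded near $\xi=0$. The singularity is therefore removable. Since $P$ has polynomial growth, it is a polynomial.

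It remains to exclude concentration at the wall. We work in the rescaled variables, where $\mathcal LX=2\phi-1\le-\frac12$ and $0\le X\le2\eta$. Let $M$ bound $|\phi_j|$ on $Q_{R+1}$. On $[t_1-\sqrt\delta,t_1]\times[0,\delta]$, the barrier
$$\sup_{\eta=\delta}|\phi_j|+\frac{2M}{\sqrt\delta}\Big(2\delta-X+\frac{t_1-t}2\Big)$$
is a supersolution that dominates $|\phi_j|$ on the parabolic boundary. Hence $|\phi_j(t_1,\eta)|\le\sup_{\eta=\delta}|\phi_j|+4M\sqrt\delta$ for $\eta\le\delta$. Let $j\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proposition}\label{order}
There is an integer $k$ with $1\le k\le N(t)$ for all $t$, such that $a$ is regularly varying of index $k-1$ and $g\ell/a(\theta)$ has a finite positive limit. Moreover $\tau=\theta^kh(\theta)$ with $h$ slowly varying.
\end{proposition}

\begin{proof}
Let $\nu=\sup\{\beta:a(r)=O(r^\beta)\}$. By \eqref{Zb} and Proposition \ref{finite}, $\nu$ is finite. Choose $\ve>0$ so that $[\nu-\ve,\nu+\ve]$ contains no integer, except possibly $\nu$. Put
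$$r_j=2^{-j}r_0,\qquad\alpha_j=r_j^{-\nu}a(r_j),\qquad\beta_j=\sup_{i\ge0}2^{-\ve|i-j|}\alpha_i.$$
The supremum is attained, at some $i(j)$, because $\alpha_i=O(2^{\ve i/2})$. Call $i$ a contact index if $\beta_i=\alpha_i$. By the triangle inequality each $i(j)$ is a contact index. The sequence $2^{\ve j}\beta_j$ is nondecreasing, and it is unbounded by the definition of $\nu$. Hence $i(j)\to\infty$.

Apply Lemma \ref{limit} along contact indices. Any limit satisfies $\sup_{Q_1}|P|=1$ and $\sup_{Q_{2^m}}|P|\le2^{m\nu+\ve|m|}$ for all $m\in\mathbf Z$. So the degrees of its homogeneous parts lie in $[\nu-\ve,\nu+\ve]$. Thus $\nu$ is an integer and $P=\pm c_\nu P_\nu$, where $c_\nu=1/\sup_{Q_1}|P_\nu|$. In particular $\alpha_{i\pm1}/\alpha_i\to1$ along contact indices.

If $j$ is large and $i(j)\ne j$, then the neighbour of $i(j)$ on the side of $j$ gives a larger value in the supremum defining $\beta_j$. This is impossible, so every large $j$ is a contact index. It follows that $a(Rr_j)/a(r_j)\to R^\nu$ for each $R$. Being monotone, $a$ is regularly varying of index $\nu$. Set $k=\nu+1$. Proposition \ref{finite} with $n=k-1$ gives $k\le N(t)$.

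Lemma \ref{limit} now applies to any sequence $\theta\to0$, with limit $\pm c_\nu P_\nu$. By \eqref{Z} and \eqref{inner}, for $0<\delta\le1$,
$$g\log\Big(1+\frac\delta g\Big)=\frac1\theta\int_{-\theta}^0\phi(t,\delta\theta)\,dt+O(\delta a(\theta)).$$
Divide by $a(\theta)$, and let $\theta\to0$ and then $\delta\to0$. This gives $g\ell/a(\theta)\to\pm c_\nu/k$, and the sign must be $+$. Finally $g\sim(c_\nu/k)\,a/|\log a|$, which is regularly varying of index $k-1$.
\end{proof}

By \eqref{inner}, $Z\ge c\theta a(\theta)$ on $\delta\le z\le2\delta$ for a fixed small $\delta$. Together with \eqref{Zb}, this shows that the function $w$ associated with $Y=Z$ in Section 3 satisfies
\begin{equation}\label{norm}
\|w\|=\theta^{k+o(1)}.
\end{equation}

\subsection{A transport identity}
Take $\chi$ as in Section 3 with $b=r_0$. Put $q=\om-\eta$ and
$$G(t,\lambda)=\int_0^\infty\chi Z_\eta\,e^{-\eta/\lambda}d\eta,\qquad\lambda>0.$$
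We have $\pa_tZ_\eta=q_{\eta\eta}$ and $q-\eta Z_\eta=q^2/\om$, while $q=\tau$ and $q_\eta=0$ at the wall. Two integrations by parts give
\begin{equation}\label{G}
(\pa_t-\pa_\lambda)G=-\frac\tau\lambda+\mathcal N,\qquad
\mathcal N=\int_0^\infty\Big[\frac{\chi q^2}{\lambda^2\om}+q\Big(\chi''-\frac{2\chi'}\lambda\Big)\Big]e^{-\eta/\lambda}d\eta.
\end{equation}
By \eqref{inner} and \eqref{RV},
$$\frac{q^2}\om\le\frac{C\tau^2}{\tau+\eta}+Ca(\theta)^2\Big(1+\frac\eta\theta\Big)^{2k}\eta.$$
Also $\tau^2\log(2+\theta/\tau)\le C\theta^2a(\theta)^2$ by \eqref{Zb}, and the cutoff terms are exponentially small. Hence
\begin{equation}\label{N}
\lambda^j|\pa_\lambda^j\mathcal N(t,\lambda)|\le C_j(\theta/\lambda)^2a(\theta)^2,\qquad0<\lambda\le\theta.
\end{equation}

Define $M_j(\theta)=\frac{(-1)^j}{j!}\pa_\lambda^jG(-\theta,\theta)$. Since $a(\theta)^2=O(g^2\ell^2)$, \eqref{G} and \eqref{N} give
\begin{equation}\label{M}
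M_j'(\theta)=\tau\theta^{-j-1}\big(1+O(g\ell^2)\big).
\end{equation}
By \eqref{inner}, $|M_j|\le C\theta^{1-j}a(\theta)$, which tends to $0$ if $j<k$. Integrating \eqref{M} from $0$ and using \eqref{RV}, we get
\begin{equation}\label{Mj}
M_j\sim\frac{\tau\theta^{-j}}{k-j},\qquad0\le j<k.
\end{equation}

\begin{lemma}\label{match}
Let $\gamma_k=\gamma+1+\frac12+\dots+\frac1k$. Then $M_k=h\,(\ell-\gamma_k+o(1))$.
\end{lemma}

\begin{proof}
Fix a small $\theta$, and put $\lambda=\theta/\ell^2$ and $d=\theta-\lambda$. Quantities without an argument are evaluated at $\theta$. Note that $\tau/\lambda\to0$ and $a\lambda=o(\tau)$. So \eqref{inner} and the expansion of the exponential integral give
\begin{equation}\label{Gin}
G(-\theta,\lambda)=\int_0^\infty\frac{\tau e^{-\eta/\lambda}}{\tau+\eta}d\eta+o(\tau)=\tau\Big(\log\frac\lambda\tau-\gamma+o(1)\Big).
\end{equation}

We compute the same quantity from \eqref{G}. For $\theta\le\sigma\le r_0$, consider the Taylor remainder
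$$W(\sigma)=G(-\sigma,\sigma-d)-\sum_{j\le k}d^jM_j(\sigma).$$
Then $W(r_0)=O(\theta^{k+1})=o(\tau)$, and
$$W'(\sigma)=\frac{h(\sigma)\,d^{k+1}}{\sigma(\sigma-d)}-\mathcal E(\sigma),$$
where $\mathcal E$ is the corresponding Taylor remainder of $\mathcal N$. By \eqref{N}, $|\mathcal E|\le C\ell^4a^2$ for $\sigma\le2\theta$, and $|\mathcal E|\le C(\theta/\sigma)^{k+1}a(\sigma)^2$ for $\sigma\ge2\theta$. We have $\theta\ell^4a^2=O(\tau g\ell^6)$ and $a(\sigma)^2=o(\sigma^{k-1}h(\sigma))$. So \eqref{RV} gives $\int_\theta^{r_0}|\mathcal E|\,d\sigma=o(\tau)$.

Next we replace $h(\sigma)$ by $h(\theta)$. For $\theta\le\sigma\le2\theta$, \eqref{Z} and \eqref{inner} give
$$|H(\tau(\sigma),\lambda)-H(\tau,\lambda)|\le Ca\,(\sigma-\theta+\lambda),$$
and $\pa_\tau H(\cdot,\lambda)\ge\ell/2$ between $\tau$ and $\tau(\sigma)$. Hence $|\tau(\sigma)-\tau|\le Cg(\sigma-d)$, and so
$$|h(\sigma)/h-1|\le C(\sigma-d)/\theta.$$
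Use this bound for $\sigma\le2\theta$ and \eqref{RV} for $\sigma\ge2\theta$. By dominated convergence in the variable $\sigma/\theta$, the replacement costs $o(\tau)$. Therefore
$$W(\theta)=-hd^{k+1}\int_\theta^\infty\frac{d\sigma}{\sigma(\sigma-d)}+o(\tau)=-\tau\log\frac\theta\lambda+o(\tau).$$
With \eqref{Mj} and \eqref{Gin}, this gives $d^kM_k=\tau(\ell-\gamma_k+o(1))$. The lemma follows because $(d/\theta)^k=1+O(\ell^{-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $\Lambda=-\log M_k$. From \eqref{M}, Lemma \ref{match} and $g=\theta^{k-1}h$, we obtain
\begin{equation}\label{ode}
\frac{d\Lambda}{ds}=\frac1{\ell-\gamma_k+o(1)},\qquad\ell=(k-1)s+\Lambda+\log\ell+o(1).
\end{equation}

Let $k\ge2$. Since $\log h=o(s)$, we have $\ell\sim(k-1)s$. Thus $\Lambda=O(\log s)$ and $\ell=(k-1)s+O(\log s)$. Then
$$\frac{d\Lambda}{ds}=\frac1{(k-1)s}+O\Big(\frac{\log s}{s^2}\Big),$$
so $s^{1/(k-1)}M_k$ has a finite positive limit. Since $h\sim M_k/\ell$, we get $h\sim Cs^{-k/(k-1)}$.

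Let $k=1$. Now $\ell=\Lambda+\log\Lambda+o(1)$ and $ds/d\Lambda=\Lambda+\log\Lambda-1-\gamma+o(1)$. Integrating,
$$2s=\Lambda^2+2\Lambda(\log\Lambda-2-\gamma)+o(\Lambda)=(\ell-2-\gamma)^2+o(\ell).$$
Hence $\ell=\sqrt{2s}+2+\gamma+o(1)$.

Undoing the scaling gives \eqref{laws}. The function $Z$ becomes $u-V\int_0^yu\,dy'$, so the last assertion is the bound $k\le N(t)<+\infty$.\qed

\section{Solutions of prescribed order}

Here we prove Theorem \ref{T2}. Fix $k\ge2$ and $V=1$. We choose, in this order, a small $\delta$, a small $\ve$, a large $K$, a small $\mu$ and a small $\theta_0=e^{-s_0}$. The solution starts at $t=-\theta_0$, and we want it to blow off at $t=0$.

\subsection{A family of data}
For $\mathbf c\in\R^k$ with $|\mathbf c|\le2\delta$, let $\Pi=L_k+\sum_{j<k}c_jL_j$, so that $\Pi(0)\ge\frac12$. Let $\chi_K$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,K]$ and to $0$ beyond $K+1$. Fix a smooth $\vartheta$ that vanishes on $[0,\frac12]$, equals $2\eta-1$ near $1$, and satisfies $0\le\vartheta<\eta$ on $(0,1)$. Set
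$$\om_0(\eta)=\eta+\theta_0Q(\eta/\theta_0)-\vartheta(\eta),\qquad Q(z)=\mu\chi_K(z)\Big(\frac{\Pi(0)}{|\log\mu|}+z\Pi'(z)\Big).$$
Since $|Q'|\le C_K\mu$, the function $\om_0$ is positive on $[0,1)$. It comes from a smooth $u_0$ satisfying \eqref{data}. We record three properties, valid for $t<0$ as long as the solution exists.

\smallskip
(a) \emph{$|\phi|\le C_K\mu$ for $\eta\le\frac14$.} Indeed $\om_0=\eta$ on $[\frac18,\frac12]$. Lemma \ref{comp} gives $\om\le C(1-\eta)$, and \eqref{low} gives a lower bound. So interior estimates yield $\phi(t,\frac14)=O(\theta_0)$, and item 3 of Proposition \ref{exist} applies.

\smallskip
(b) \emph{$N(t)\le k+1$.} Initially $Z_\eta$ has the sign of $\om_0-\eta$, which changes sign at most $k+1$ times. As $Z$ vanishes at $\eta=0$, the same bound holds for $Z$. Sturm's theorem applies because $\om\le C(1-\eta)$ makes $Z$ negative near $\eta=1$.

\smallskip
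(c) \emph{Let $w$ be associated with $Y=Z$ and $b=\frac14$. Then $\|w(s_0)/(\mu\theta_0)-\Pi\|$ is as small as we wish, uniformly in $\mathbf c$.} For $\eta\le\frac12$, initially $Z/\theta_0=\int_0^zQ/(z'+Q)\,dz'$, and $z+Q=(z+Q(0))(1+O(\mu))$. Thus $Z/(\mu\theta_0)$ converges boundedly to $\Pi(0)+\int_0^z\chi_K\Pi'$ as $\mu\to0$. This limit tends to $\Pi$ in norm as $K\to\infty$.

\subsection{The trapped region}
Let $F^+=F_{k,\delta^2}$ and $F^-=F_{k-1,\delta^{-2}}$. Take $\ve$ so small that Lemma \ref{cone} applies to both. By (c), and since $m_j=w_j+o(1)\|w\|$ as $\ve\to0$, we may arrange that $F^+(s_0)\ge\frac12\delta^2\mu^2\theta_0^2$, and that $F^-(s_0)>0$ when $|\mathbf c|=2\delta$.

Let $s^*(\mathbf c)\in[s_0,+\infty]$ be the supremum of the $s$ such that on $[s_0,s)$ the solution exists, $\tau<\ve\theta$ and $F^-<0$.

\begin{lemma}\label{trap}
On $[s_0,s^*)$,
\begin{equation}\label{two}
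c\,\delta\mu\theta_0(\theta/\theta_0)^{k+\frac12}\le\|w\|\le C\mu\theta_0(\theta/\theta_0)^{k-\frac12}.
\end{equation}
If $s^*<+\infty$, then the solution exists beyond $s^*$ and $F^-(s^*)\ge0$. If in addition $F^-(s^*)=0$, then $F^-$ is strictly increasing near $s^*$.
\end{lemma}

\begin{proof}
Since $\theta_0$ is chosen last, \eqref{F} gives $F^+\ge\frac14\delta^2\mu^2\theta_0^2(\theta/\theta_0)^{2k+1}$. This proves the lower bound in \eqref{two} and makes $\mathcal R$ negligible compared with $\|w\|^2$. The inequality $F^-<0$ gives $\sum_{j<k}m_j^2\le\delta^2\|w\|^2$. So \eqref{E} with $n=k-1$ proves the upper bound.

As $k\ge2$, we have $\|w\|\le C\mu\theta$. By (a) and \eqref{inner} on $1\le z\le2$, it follows that $g\log(1+1/g)\le C_K\mu$. Hence $\tau\le\ve\theta/2$.

The inequalities $F^+>0>F^-$ and continuity in $s$ give
$$\big\|\,w/\|w\|-L_k\big\|\le C_k\delta.$$
The polynomial $L_k$ has $k$ simple positive zeros. So for small $\delta$ there is $z_1>0$, depending only on $k$, such that $Z(t,\cdot)$ has alternating signs at $k+1$ points of $\{z>z_1\}$, the first sign being positive.

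Suppose the solution blows off at $s^*<+\infty$. Apply Proposition \ref{finite} with $n=0$ at that blow-off point. Shortly before it, $Z$ is negative somewhere in $\{z<z_1\}$. Since $Z>0$ next to the wall, we get $N(t)\ge k+2$, contradicting (b). Thus the solution continues beyond $s^*$, with $\tau<\ve\theta$, and so $F^-(s^*)\ge0$. The last claim follows from \eqref{F}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Suppose that $s^*(\mathbf c)<+\infty$ for every $\mathbf c$. By Lemma \ref{trap} and item 2 of Proposition \ref{exist}, $s^*$ is continuous. Since $F^-(s^*)\ge0$ and $w(s^*)\ne0$, the map
$$\mathbf c\mapsto(\mu\theta_0)^{-1}(m_0,\dots,m_{k-1})(s^*(\mathbf c))$$
is continuous and has no zero on the ball $|\mathbf c|\le2\delta$. On the boundary sphere $s^*=s_0$, and by (c) the map differs from the identity by less than $\delta$. This contradicts Brouwer's theorem.

Hence $s^*(\mathbf c)=+\infty$ for some $\mathbf c$. That solution exists for all $t<0$ and satisfies $\tau<\ve\theta$, so it blows off at $t=0$. Comparing \eqref{two} with \eqref{norm}, we see that its order is $k$. The case of general $V$ follows by scaling.\qed

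\section{Size of the exceptional set}

In this section we prove Theorem \ref{T3}. Fix $u_0$. By Lemma \ref{comp}, $x^*(V)$ is nonincreasing in $V$. We show that it drops steeply wherever the order is large.

\subsection{Construction of a barrier function}

\begin{lemma}\label{Phi}
For every $\ve>0$ there are $\kappa>0$ and a smooth function $\Phi$ on an interval $[z_0,z_1]\subset(0,+\infty)$ with the following properties. It is positive inside, vanishes at both ends, is at least $\frac12$ on $[\frac15,1]\subset[z_0,z_1]$, and satisfies
$$(\pa_t-\pa_\eta\eta\pa_\eta)\big(\theta^\ve\Phi(\eta/\theta)\big)\le-\kappa\theta^{\ve-1}.$$
\end{lemma}

\begin{proof}
Let $\Phi=1+\kappa(\log z+\sqrt z-z)$. It is concave and tends to $-\infty$ at $0$ and at $+\infty$. Let $[z_0,z_1]=\{\Phi\ge0\}$. The left side of the inequality equals
$$-\theta^{\ve-1}\Big[\ve\Phi+\kappa\Big(\frac1{4\sqrt z}-\frac{\sqrt z}2+z-2\Big)\Big].$$
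The expression in parentheses is at least $1$ outside a fixed compact interval containing $[\frac15,1]$. On that interval, $\Phi\ge\frac12$ and the bracket is at least $\kappa$, provided $\kappa$ is small.
\end{proof}

Extended by zero, $\Phi$ has a corner at each end. These corners play for subsolutions the role that ridges play for supersolutions in \cite{Se,WZ}.

\subsection{Dependence on the injection speed}

\begin{proposition}\label{drop}
If the order at $V$ is at least $m\ge2$ and $\frac1m<\alpha<1$, then $x^*(V)-x^*(V+\delta)\ge\delta^\alpha$ for all small $\delta>0$.
\end{proposition}

\begin{proof}
After scaling and slightly decreasing $\alpha$, we may take $V=1$. Fix $\ve\in(0,1)$ with $\alpha(m-2\ve)>1$, and put $r=\delta^\alpha$. Suppose that the solution with injection $1+\delta$ exists up to and including $t=-r$. Let $\tilde X$ be its Von Mises variable. By Lemma \ref{comp}, $E=\tilde X-X\ge0$.

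We first claim that, for suitable small constants $\theta_1$ and $c$ independent of $\delta$,
\begin{equation}\label{EB}
E\ge B:=c\,\delta\,(\theta^\ve-\theta_1^{\ve-1}\theta)\,\Phi(z)\quad\text{for }r\le\theta\le\theta_1,\ z_0\le z\le z_1.
\end{equation}
The barrier vanishes on the parabolic boundary of this region. By Lemma \ref{Phi},
$$B_t-(\eta B_\eta)_\eta\le-\kappa c\delta\theta^{\ve-1}+Cc\delta\theta_1^{\ve-1},\qquad|B_\eta|+\eta|B_{\eta\eta}|\le Cc\delta\theta^{\ve-1}\le C\delta/r,$$
and $\delta/r\to0$.

By \eqref{eqs}, $X_t=1+\mathcal F(X_\eta,\eta X_{\eta\eta})$, where $\mathcal F(A,A')=-1/A+A'/A^2$. The gradient of $\mathcal F$ at $(1,0)$ is $(1,1)$. By Lemma \ref{small} and \eqref{Zb}, $(X_\eta,\eta X_{\eta\eta})$ is close to $(1,0)$ in the region if $\theta_1$ is small. At a negative minimum of $E-B$ we would therefore have
\begin{align*}
B_t\ge E_t&\ge\delta+\mathcal F(X_\eta+B_\eta,\eta X_{\eta\eta}+\eta B_{\eta\eta})-\mathcal F(X_\eta,\eta X_{\eta\eta})\\
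&\ge\delta+(\eta B_\eta)_\eta-\tfrac12\kappa c\delta\theta^{\ve-1}.
\end{align*}
This is impossible once $Cc\theta_1^{\ve-1}\le1$. So \eqref{EB} holds.

Let $\mu=r^{m-1-\ve}$. By \eqref{Zb} and Proposition \ref{order}, $\tilde X\ge X\ge\eta-\mu r$ on the rectangle $[-5r,-r]\times[0,r]$. On the side $\eta=r$, \eqref{EB} improves this to
$$\tilde X\ge r-\mu r+c'\delta r^\ve\ge r+\mu r,$$
because $r^{m-2\ve}=o(\delta)$. Hence the barrier
$$\underline X=(1+\mu)\eta+\frac\mu2(t+r)$$
lies below $\tilde X$ on the parabolic boundary of the rectangle. At a negative minimum of $\tilde X-\underline X$, \eqref{eqs} would give $\frac\mu2\ge\tilde X_t\ge1-\frac1{1+\mu}$, which is false for $\mu<1$. Thus $\tilde X(-r,\eta)\ge\eta$ for $\eta\le r$. But the wall shear of this solution is positive at $t=-r$, so $\tilde X(-r,\eta)=O(\eta^2)$ as $\eta\to0$. This contradiction proves the proposition.
\end{proof}

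\subsection{Proof of Theorem \ref{T3}}
Fix $\alpha\in(\frac1m,1)$. Let $\Sigma_n$ be the set of $V\ge1/n$ such that $x^*(V)-x^*(V+\delta)\ge\delta^\alpha$ for all $0<\delta\le1/n$. By Proposition \ref{drop}, the exceptional set lies in $\bigcup_n\Sigma_n$.

If $V_1,\dots,V_J\in\Sigma_n$ are at mutual distance at least $\delta\le1/n$, then the intervals $(V_i,V_i+\delta)$ are disjoint. Monotonicity of $x^*$ gives $J\delta^\alpha\le x^*(1/n)$. So $\Sigma_n$ can be covered by $O(\delta^{-\alpha})$ intervals of length $2\delta$, and its Hausdorff dimension is at most $\alpha$. Taking the union over $n$ and letting $\alpha\to1/m$ finishes the proof.\qed

\end{document}
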